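\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
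\newcommand{\one}{\mathbf{1}}
\newcommand{\seq}{\subseteq}
\newcommand{\Leb}{\operatorname{Leb}}

\title[Products of many infinite sets]{Products of many infinite sets in dense subsets of amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be an infinite amenable group, and let $A\seq G$ have positive measure for some bi-invariant mean. We show that, for every $k$, the set $A$ contains a product $B_1\cdots B_k$ of $k$ infinite sets. This answers a question of Kra, Moreira, Richter, and Robertson. For countable groups, the result was known when $k=2$ and when $G$ is abelian. It also extends the productset theorem of Andrews, Conant, and Goldbring for stable sets from two factors to any number. The proof realizes the iterated means in all $k!$ orders inside one independent system of probability algebras, and then applies the hypergraph removal lemma.
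\end{abstract}

\maketitle

\section{Introduction}

A \emph{mean} on a set is a finitely additive probability measure on its power set. A group $G$ is amenable exactly when it carries a \emph{bi-invariant} mean, that is, one preserved by left and right translations. If $(\Phi_n)$ is a two-sided F{\o}lner sequence in $G$ and $A\seq G$, then the upper density
\[
\limsup_{n\to\infty}\frac{|A\cap\Phi_n|}{|\Phi_n|}
\]
equals $m(A)$ for some bi-invariant mean $m$. We say that $A$ has the \emph{$k$-fold productset property} if $B_1\cdots B_k\seq A$ for some infinite $B_1,\ldots,B_k\seq G$.

This paper concerns a question of Kra, Moreira, Richter, and Robertson \cite[Section 8]{KMRR}, whose case $k=3$ is raised again in \cite[Question 5.19]{survey}.

\begin{question}\label{q:main}
Let $G$ be a countably infinite amenable group, and let $A\seq G$ have positive upper density along a two-sided F{\o}lner sequence. Does $A$ have the $k$-fold productset property for every $k$?
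\end{question}

For $G=\Z$ and $k=2$, this is the sumset conjecture of Erd\H{o}s. Building on \cite{DGJLLM}, Andrews, Conant, and Goldbring \cite{ACG} proved the $2$-fold property for sets $A$ of positive Banach density in amenable groups, provided that $A$ is \emph{stable}, i.e., the relation $x\cdot y\in A$ omits some finite half graph. Moreira, Richter, and Robertson \cite{MRR} then answered Question \ref{q:main} for $k=2$. Model-theoretic treatments of two factors were given by Martin-Pizarro and Palac\'in \cite{MPP1,MPP2}. For arbitrary $k$, the question was settled for $\Z$ in \cite{KMRR}, and recently for countable abelian groups by Li and Su \cite{LS} and by Ackelsberg, Jamneshan, and Shalom \cite{AJS}.

We answer Question \ref{q:main} in full, and without assuming countability.

\begin{theorem}\label{thm:main}
Let $m$ be a bi-invariant mean on an infinite group $G$. If $A\seq G$ and $m(A)>0$, then $A$ has the $k$-fold productset property for every $k\geq1$.
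\end{theorem}

Left invariance alone is not enough, even for $k=2$ (Remark \ref{rem:left}). It is enough for stable sets, so the theorem of \cite{ACG} holds with any number of factors under its original hypothesis (Corollary \ref{cor:stable}).

An observation of Di Nasso, recorded in \cite{ACG}, characterizes sumsets by two ultrafilters whose sums in both orders contain $A$. In Section \ref{sec:means} we give a related sufficient condition for $k$ factors, which plays the role of the Erd\H{o}s cubes of \cite{KMRR}. We build a probability algebra in which each order of taking means in $b_1,\ldots,b_k$ turns ``$b_1\cdots b_k\in A$'' into an event. It suffices to show that these $k!$ events have a non-null intersection.

We then introduce the variables one at a time. Using the symmetry $(b_i,b_{i+1})\mapsto(b_ig^{-1},gb_{i+1})$, we show in Sections \ref{sec:equiv} and \ref{sec:couplings} that the measure can be changed so that a variable introduced \emph{between} two earlier factors has no effect on the event. This argument does not apply to a variable introduced at either end of the product. In Section \ref{sec:proof} we handle such variables with the hypergraph removal lemma, which is the only deep result used in the proof.

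\section{The productset property and iterated means}\label{sec:means}

It suffices to prove Theorem \ref{thm:main} for countable groups. Indeed, by Day's convexity argument, for each finite $F\seq G$ and $\epsilon>0$ there is a finitely supported probability measure on $G$ that gives $A$ mass at least $m(A)/2$, and is moved by less than $\epsilon$ in $\ell^1$ under left and right translations from $F$. By closing off, we find a countably infinite subgroup $G_0$ that supports such measures for all finite $F\seq G_0$ and all $\epsilon$. A limit of them is a bi-invariant mean on $G_0$ giving positive mass to $A\cap G_0$.

For the proof of Theorem \ref{thm:main}, we therefore fix a countably infinite group $G$, a bi-invariant mean $m$, a set $A$ with $m(A)>0$, and $k\geq 1$. We write $[k]=\{1,\ldots,k\}$.

\subsection{Independent systems}
An \emph{algebra} will mean the $\sigma$-algebra of a probability space, modulo null sets. We write $\phi\in\cB$ if $\phi$ is a bounded real $\cB$-measurable function, and $\phi\perp\cB$ if $\E(\phi\mid\cB)=0$. \emph{Independence over $\cC$} means conditional independence. If $\cC\seq\cA$, then $\cA$ is independent from $\cB$ over $\cC$ if and only if $\phi\perp\cC$ implies $\phi\perp\cB$ for all $\phi\in\cA$. Orthogonality to a join $\bigvee_s\cB_s$ can be tested on finite products of functions from the $\cB_s$.

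The next notion is borrowed from stability theory \cite[Chapter XII]{Shelah}.

\begin{definition}
Let $I$ be a poset in which every element has finitely many elements below it, and let $(\cB_\nu)_{\nu\in I}$ be an increasing family of subalgebras of an algebra. For a down-set $K\seq I$, put $\cB_K=\bigvee_{\nu\in K}\cB_\nu$. The family is an \emph{independent system} if $\cB_K$ is independent from $\cB_{K'}$ over $\cB_{K\cap K'}$ for all down-sets $K,K'$.
\end{definition}

By the usual calculus of independence, it is enough to find one well-ordering extending the order of $I$ in which each $\cB_\nu$ is independent from its predecessors over $\cB_{<\nu}=\bigvee_{\nu'<\nu}\cB_{\nu'}$. The algebra $\cB_I$ is then determined by the $\cB_\nu$ and the inclusions among them.

If $I$ is countable and each $\cB_\nu$ is generated by a real random variable $z_\nu$, then the $z_\nu$ can be generated recursively as
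\begin{equation}\label{eq:noise}
z_\nu=F_\nu(z_{<\nu},e_\nu),
\end{equation}
where the $F_\nu$ are Borel and the $e_\nu$ are independent and uniform in $[0,1]$. Conversely, given the $z_\nu$, we recover this joint law by drawing each $e_\nu$ independently from its conditional law given $z_\nu$.

\begin{lemma}\label{lem:sample}
Let $(\cB_\nu)$ be an independent system, let $K,K_1,\ldots,K_r$ be down-sets, and let $\phi_s\in\cB_{K_s}$ be bounded by $1$. Then there are $\phi_s^\omega\in\cB_{K\cap K_s}$, bounded by $1$ and depending on a random parameter $\omega$, such that for all $X\seq[r]$,
\[
\E\Big(\prod_{s\in X}\phi_s\Bigm|\cB_K\Big)=\int\prod_{s\in X}\phi_s^\omega\,d\omega.
\]
\end{lemma}
\begin{proof}
Closing off under the relevant conditional expectations, we may assume that $I$ is countable and that the algebras are separable. By \eqref{eq:noise}, $\phi_s$ is a function of $(z_\nu)_{\nu\in K\cap K_s}$ and $\omega=(e_\nu)_{\nu\notin K}$. The variable $\omega$ is independent of $\cB_K$.
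\end{proof}

\subsection{Iterated means in all orders}
Fix a set of \emph{letters}, where each letter $x$ comes with a set $V_x$ and a mean $m_x$ on $V_x$. Each $i\in[k]$ is a letter, with $(V_i,m_i)=(G,m)$. The other letters will be specified in Section \ref{sec:equiv}.

Given an algebra $\cB$, consider uniformly bounded families $(\phi(v))_{v\in V_x}$ of functions in $\cB$. Define the integral of such a family to be the $m_x$-mean of $\int\phi(v)$. The completion of this space of families is the space of bounded functions of an algebra $\cU_x\cB$. It contains $\cB$ as the constant families. For $\cB'\seq\cB$, conditional expectation onto $\cU_x\cB'$ is computed separately for each $v$.

We define nodes and closed sets by simultaneous recursion. A \emph{node} is a pair $(J,x)$, where $J$ is a finite closed set of nodes in which the letter $x$ does not occur. A set $K$ of nodes is \emph{closed} if, for every $(J,x)\in K$, it contains
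\[
Jx:=J\cup\{(J',x):J'\seq J\text{ is closed}\}.
\]
We order nodes by letting $Jx$ be the set of nodes below or equal to $(J,x)$. The closed sets are then the down-sets. The following construction iterates a form of the independence theorem for ultraproducts of Elek and Szegedy \cite{ES}.

\begin{proposition}\label{prop:universal}
There is an independent system $(\cL_\nu)$, indexed by the nodes, together with identifications $\cL_{Jx}=\cU_x\cL_J$. These identifications respect inclusions $J'\seq J$ and send $\cL_J$ to the constant families.
\end{proposition}
\begin{proof}
Well-order the nodes compatibly with their order. At the node $(J,x)$, we amalgamate $\cU_x\cL_J$ independently with the algebra built so far, over the algebra generated by the nodes below $(J,x)$. The two copies of this last algebra agree, provided that the algebras $\cL_\nu$ ($\nu\in J$) and $\cU_x\cL_{J'}$ ($J'\seq J$ closed) form an independent system inside $\cU_x\cL_J$.

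To check this, list $J$ as $\nu_1,\ldots,\nu_n$, compatibly with the order. Enumerate $Jx$ starting with $(\emptyset,x)$. For $t=1,\ldots,n$, continue with $\nu_t$ and then with all $(J',x)$ such that $\nu_t\in J'\seq\{\nu_1,\ldots,\nu_t\}$, in order of size. The predecessors of $\nu_t$ lie in $\cU_x\cL_{\{\nu_1,\ldots,\nu_{t-1}\}}$, so the required independence for $\nu_t$ is inherited from $\cL_J$.

Now consider $(J',x)$. Apart from $\cL_{\nu_t}$, which is below it, each predecessor lies in some $\cU_x\cL_{J_s}$ with $J_s\not\supseteq J'$. Take families $\phi_s(v)\in\cL_{J_s}$ bounded by $1$. Apply Lemma \ref{lem:sample} and sample $\omega$ independently $M$ times. For each $v$, we find that $\E(\prod_s\phi_s(v)\mid\cL_{J'})$ is within $M^{-1/2}$ in $L^2$ of an average of $M$ products of functions from the $\cL_{J'\cap J_s}$, all bounded by $1$. This estimate is uniform in $v$. So the conditional expectation of $\prod_s\phi_s$ onto $\cU_x\cL_{J'}$ belongs to $\bigvee_s\cU_x\cL_{J'\cap J_s}$, as required.
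\end{proof}

A \emph{word} is a sequence $\tau$ of distinct elements of $[k]$, and $v(\tau)$ is its set of entries. Put $J_\emptyset=\emptyset$ and $J_{\tau i}=J_\tau i$. For $W\seq G^{v(\tau)}$, we define an indicator function $W^\tau\in\cL_{J_\tau}$. For the empty word it is the constant $0$ or $1$, according as $W$ is empty or not. For the word $\tau i$, it is the family $(W_g^\tau)_{g\in G}$, where $W_g$ is the slice of $W$ on which the $i$th variable equals $g$. The map $W\mapsto W^\tau$ preserves intersections. If $W$ does not depend on the $i$th variable, then deleting $i$ from $\tau$ does not change $W^\tau$.

\begin{proposition}\label{prop:criterion}
Let $W\seq G^k$, and suppose that $\int\prod_\sigma W^\sigma>0$, where $\sigma$ ranges over the words of length $k$. Then $B_1\times\cdots\times B_k\seq W$ for some infinite $B_1,\ldots,B_k\seq G$.
\end{proposition}
\begin{proof}
Call such a set $W$ \emph{large}, and put $Z=\prod_\sigma W^\sigma$. Fix $i\in[k]$, and view the slices $W_g$ as subsets of $G^k$ that do not depend on the $i$th variable. Let $\tau$ range over the orderings of $[k]\setminus\{i\}$, and put $J=\bigcup_\tau J_\tau$ and $\psi=\E(Z\mid\cL_J)$. We have
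\[
\int\prod_\sigma(W\cap W_g)^\sigma=\int\psi\prod_\tau W_g^\tau.
\]
Since $\cL_{Ji}=\cU_i\cL_J$, the $m$-mean of this quantity is
\[
\int\psi\prod_\tau W^{\tau i}\geq\int\psi Z=\int\psi^2>0.
\]
As $m$ vanishes on finite sets, $W\cap W_g$ is large for infinitely many $g$.

Start with all $B_i$ empty and cycle through $i\in[k]$. At each step, add a new such $g$ to $B_i$, and replace the current large set by its intersection with its slice at $g$. By induction, any $(b_1,\ldots,b_k)$ in the current set satisfies $\prod_i(B_i\cup\{b_i\})\seq W$. Since large sets are nonempty, the result follows.
\end{proof}

\section{Equivariant functions}\label{sec:equiv}

\subsection{Products with extra factors}
We call rational numbers \emph{places}, and we enlarge the product $b_1\cdots b_k$ by allowing a factor at every place. Let $\Omega$ be the set of $h\colon\Q\to G$ such that $h_j=1$ for all but finitely many $j$. Let $\pi(h)$ be the ordered product of the $h_j$, and let $\one\in\Omega$ be the constant tuple. For finite $U\seq\Q$, we identify $G^U$ with the set of tuples supported on $U$.

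Let $\Gamma$ be the group of compactly supported step functions $\R\setminus\Q\to G$ with finitely many jumps, all at places. It acts on $\Omega$, one coordinate at a time, by
\begin{equation}\label{eq:action}
(\gamma h)_j=\gamma(j^-)\,h_j\,\gamma(j^+)^{-1}.
\end{equation}
The orbits are the fibers of $\pi$. For finite nonempty $S\seq\Q$, let $\Gamma^S\cong G^{|S|-1}$ be the subgroup of functions that jump only in $S$. Then $\Gamma$ is transitive on the coordinates outside $S$, and $\Gamma^S$ is the stabilizer of $\one$ in that action.

For $i\in[k]$, the group $\Gamma$ acts on $V_i=G$ by \eqref{eq:action} with $j=i$, and it preserves $m$. The remaining letters, called \emph{samples}, consist of $\aleph_1$ copies of each countably infinite $\Gamma$-set with an invariant mean, up to isomorphism. The formula $(\gamma\phi)(v)=\gamma(\phi(\gamma^{-1}v))$ recursively defines compatible actions of $\Gamma$ on all $\cL_J$.

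A \emph{shape} is an acyclic directed graph $P$ with vertex set $v(P)\seq[k]$. Shapes are ordered by inclusion of vertices and arrows. If $i\notin v(P)$, then $Pi$ is obtained by adding the vertex $i$ and an arrow to $i$ from every vertex of $P$. In this way words are shapes. The \emph{graph} of a node $(J,x)$ is the union $P$ of the graphs of the members of $J$ if $x$ is a sample, and is $Px$ if $x\in[k]$. Let $K_P$ be the closed set of nodes whose graph is contained in $P$, and put $\cM_P=\cL_{K_P}$. Note that $K_P\cap K_{P'}=K_{P\cap P'}$.

\begin{definition}
An \emph{equivariant function} is a uniformly bounded map $h\mapsto\phi(h)\in\cL_J$ on $\Omega$, with $J$ finite and closed, such that $\phi(\gamma h)=\gamma\phi(h)$ for all $\gamma\in\Gamma$. The number $\int\phi(h)$ depends only on $\pi(h)$, and we let $\int\phi$ be its $m$-mean. Let $\cE$ be the algebra obtained by completion.

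A map on $\Omega$ or on $G^U$ \emph{omits} $S$ if it does not depend on the coordinates in $S$. For a shape $P$ and a finite set $S$ of places, $\cE(P,S)$ is the subalgebra of $\cE$ generated by the equivariant functions that omit $S$ and have $J\seq K_P$.
\end{definition}

If $S\neq\emptyset$ and $\phi$ omits $S$, then $\int\phi(h)=\int\phi$ for all $h$. So evaluation at any $h$ extends to an embedding of $\cE(P,S)$ in $\cM_P$. Moreover, every $\Gamma^S$-invariant function in $\cL_J$, with $J\seq K_P$ finite and closed, is $\phi(\one)$ for some $\phi\in\cE(P,S)$.

For $i\in[k]\setminus v(P)$, substituting the letter $i$ at the place $i$ gives a map
\[
\iota_i\colon\cE(P,S)\to\cE(Pi,S\cup\{i\}),\qquad (\iota_i\phi)(h)=\big(\phi(h[i:=g])\big)_{g\in V_i}.
\]
Here $h[i:=g]$ is $h$ with its $i$th coordinate replaced by $g$. By bi-invariance of $m$, the map $\iota_i$ preserves integrals. It fixes the functions that omit $i$.

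Let $f\in\cE(\emptyset,\emptyset)$ be given by $f(h)=1_A(\pi(h))$. Define $f^\emptyset=f$ and $f^{\tau i}=\iota_if^\tau$. If $W=\{b\in G^k:b_1\cdots b_k\in A\}$ and $\sigma$ has length $k$, then $f^\sigma(\one)=W^\sigma$. By Proposition \ref{prop:criterion}, Theorem \ref{thm:main} is reduced to
\begin{equation}\label{eq:goal}
\int\prod_{\sigma}f^\sigma>0,
\end{equation}
where $\sigma$ ranges over the words of length $k$.

\subsection{Independence}
The purpose of the samples is to turn a correlation with arbitrary functions into a correlation with equivariant ones. This is similar to the use of sated extensions by Austin \cite{Austin}.

\begin{lemma}\label{lem:sated}
Let $S\neq\emptyset$ and $U$ be disjoint finite sets of places, let $\phi\in\cE(P,S)$, and let $\epsilon>0$. For $1\leq s\leq r$, let $P_s$ be a shape, let $U_s\seq U$, and let $\psi_s$ be a map on $G^U$ that omits $U_s$ and whose values are functions bounded by $1$. Put
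\[
\cD=\bigvee_{s=1}^r\cE(P\cap P_s,S\cup U_s).
\]
\begin{enumerate}[$(a)$]
\item If $\psi_s(h)\in\cM_{P_s}$ and $\int\phi(h)\prod_s\psi_s(h)\geq\epsilon$ for all $h\in G^U$, then $\phi\not\perp\cD$.
\item If $P_s=P$ for all $s$, then $(a)$ also holds when the $\psi_s(h)$ lie in an arbitrary extension of the algebra generated by the $\phi(h)$.
\item Let $i\in[k]\setminus(S\cup U\cup v(P))$, and suppose that some $j\in S$ is adjacent to $i$ in the ordered set $S\cup U\cup\{i\}$. Suppose that $P_s\seq P$ and $\psi_s(h)\in\cM_{P_si}$, and let $\psi_0(h)\in\cM_P$ be bounded by $1$. If $\int(\iota_i\phi)(h)\prod_{s=0}^r\psi_s(h)\geq\epsilon$ for all $h\in G^U$, then $\phi\not\perp\cD\vee\cE(P,S\cup\{i\})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose an equivariant function $\phi'$ omitting $S$, with values in $\cL_J$ for a finite closed $J\seq K_P$, such that $\|\phi-\phi'\|_1<\epsilon/4$. We regard maps on $G^U$ as maps on $\Omega$ that ignore the other coordinates.

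Part $(a)$. Let $H=\Gamma^{S\cup U}$, and let $(\Phi_n)$ be a right F{\o}lner sequence in $H$. Apply Lemma \ref{lem:sample}, with $K=J$, to the finitely many functions $\psi_s(\gamma\one)$ for $\gamma\in\Phi_n$, indexed by $s$ and by the restriction of $\gamma\one$ to $U\setminus U_s$. A suitable value of $\omega$ gives maps $\psi_{s,n}$ on $G^U$, omitting $U_s$, bounded by $1$, and with values in $\cL_{J\cap K_{P_s}}$, such that
\begin{equation}\label{eq:average}
\frac1{|\Phi_n|}\sum_{\gamma\in\Phi_n}\int\phi'(\gamma\one)\prod_s\psi_{s,n}(\gamma\one)\geq\frac\epsilon2.
\end{equation}

Evaluation at one irrational point in each bounded gap of $S\cup U$ defines a homomorphism $\rho\colon\Gamma\to H$ that is the identity on $H$. Let $\Gamma$ act on $\N\times H$ by $\eta\cdot(n,\gamma)=(n,\gamma\rho(\eta)^{-1})$. An ultralimit of the uniform measures on $\{n\}\times\Phi_n$ is an invariant mean. Let $x$ be a corresponding sample that does not occur in $J$, and define
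\[
\Psi_s=\big(\gamma^{-1}\psi_{s,n}(\gamma\one)\big)_{(n,\gamma)}\in\cU_x\cL_{J\cap K_{P_s}}.
\]
If $\eta\in\Gamma^{S\cup U_s}$, then $\gamma\eta\one$ and $\gamma\one$ agree on $U\setminus U_s$. So $\Psi_s$ is $\Gamma^{S\cup U_s}$-invariant, and hence is the value at $\one$ of an element of $\cE(P\cap P_s,S\cup U_s)$. By \eqref{eq:average}, $\int\phi'(\one)\prod_s\Psi_s\geq\epsilon/2$. Therefore $\int\phi(\one)\prod_s\Psi_s>0$.

Part $(b)$. Only the choice of $\psi_{s,n}$ changes. At each point of the probability space, replace the finitely many numbers $\psi_s(\gamma\one)$, indexed as above, by signs that maximize $\sum_{\gamma\in\Phi_n}\phi(\gamma\one)\prod_s\psi_s(\gamma\one)$. This sum is affine in each of the numbers, so it does not decrease. The signs can be chosen as Borel functions of the $\phi(\gamma\one)$, so they lie in $\cM_P$. Now continue as in $(a)$.

Part $(c)$. Let $H=\Gamma^{S\cup U\cup\{i\}}$. Write $H=H_0\times G$, where the second factor is the value on the gap between $i$ and $j$. For $\gamma=(\gamma_0,c)$, the restriction of $\gamma\one$ to $U$ depends only on $\gamma_0$. The coordinate $(\gamma\one)_i$ is $cd^{-1}$ if $j<i$, and $dc^{-1}$ if $j>i$, where $d$ depends only on $\gamma_0$. Give $c$ the mean $m$ in the first case, and its image under inversion in the second. This mean is right-invariant, and for each $\gamma_0$ it makes $(\gamma\one)_i$ distributed according to $m$.

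Let $(\Phi_n)$ be a right F{\o}lner sequence in $H_0$, and apply Lemma \ref{lem:sample} as before, now with $K=Ji$. This moves the values of $\psi_0$ into $\cL_J$, and those of $\psi_s$ into $\cU_i\cL_{J\cap K_{P_s}}$ for $s\geq1$. Approximate the latter by families indexed by $V_i$. We obtain maps $\psi_{s,n}$ on $G^{U\cup\{i\}}$, where $\psi_{0,n}$ omits $i$ and $\psi_{s,n}$ omits $U_s$. They satisfy \eqref{eq:average} with the average taken first over $c$ and then over $\gamma_0\in\Phi_n$. These averages again define a right-invariant mean on $\N\times H$, and we finish as in $(a)$.
\end{proof}

\begin{proposition}\label{prop:markov}
If $S\neq\emptyset$, then $\cE(P,S)$ is independent from $\bigvee_s\cE(P_s,S_s)$ over $\bigvee_s\cE(P\cap P_s,S\cup S_s)$.
\end{proposition}
\begin{proof}
Suppose that $\phi\in\cE(P,S)$ and $\int\phi\prod_s\psi_s>0$, for finitely many equivariant functions $\psi_s\in\cE(P_s,S_s)$. Fix $j\in S$, and take an unused sample given by $(G,m)$ with the action \eqref{eq:action} at $j$. Substituting this sample at the place $j$, as in the definition of $\iota_i$, preserves integrals and shapes, and fixes $\phi$. So we may assume that every $\psi_s$ omits $j$. Then $\int\phi(h)\prod_s\psi_s(h)$ is constant in $h$. Apply Lemma \ref{lem:sated}$(a)$ with $U_s=S_s\setminus S$ and $U=\bigcup_sU_s$.
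\end{proof}

Let $N=\Q_{<0}\cup\{1,\ldots,k+1\}$. For a shape $P$, a set $S$ with $v(P)\seq S\seq[k]$, and $i\in[k]\setminus S$, define
\[
\cB_{P,i}(S)=\bigvee_{\substack{j,j'\in N\\ j\leq i\leq j'}}\iota_i\cE(P,S\cup\{j,j'\})\ \vee\bigvee_{P'\subsetneq P}\cE(P'i,S\cup\{i\}).
\]
This algebra contains $\cE(P,S\cup\{i\})$.

\begin{proposition}\label{prop:subst}
Let $P$, $S$, and $i$ be as above.
\begin{enumerate}[$(a)$]
\item The algebra $\iota_i\cE(P,S)$ is independent from $\bigvee_{P'\subsetneq Pi}\cE(P',S\cup\{i\})$ over $\iota_i\cD$, where $\cD=\cE(P,S\cup\{i\})\vee\bigvee_{P'\subsetneq P}\cE(P',S)$.
\item If $l\in[k]\setminus(S\cup\{i\})$, then $\cE(Pi,S\cup\{i,l\})$ is independent from $\cB_{P,i}(S)$ over $\cB_{P,i}(S\cup\{l\})$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part $(a)$. This is trivial if $S=\emptyset$. Otherwise, let $\phi\in\cE(P,S)$ with $\phi\perp\cD$. By Lemma \ref{lem:sated}$(c)$ with $U=\emptyset$, the function $(\iota_i\phi)(\one)$ is orthogonal to $\cM_P\vee\bigvee_{P'\subsetneq P}\cM_{P'i}$. It lies in $\cL_K$, where $K$ is the union of the sets $Ji$ for finite closed $J\seq K_P$. Any node of $K$ whose graph is not $Pi$ belongs to $K_P$ or to some $K_{P'i}$ with $P'\subsetneq P$. Since $(\cL_\nu)$ is an independent system, $(\iota_i\phi)(\one)\perp\bigvee_{P'\subsetneq Pi}\cM_{P'}$.

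Part $(b)$. We assume $l>i$, the other case being symmetric. Let $\theta\in\cE(Pi,S\cup\{i,l\})$ with $\theta\perp\cB_{P,i}(S\cup\{l\})$. It suffices to show that
\[
\int\theta\,\psi\prod_{j\in X}\iota_i\phi_j=0,
\]
where $X\seq N$ is a finite set of places less than $i$, $\phi_j\in\cE(P,S\cup\{j\})$, and $\psi$ is a product of functions from $\cE(P,S\cup\{i\})$ and from the $\cE(P'i,S\cup\{i\})$ with $P'\subsetneq P$. We use induction on $|X|$. The case $X=\emptyset$ follows from Proposition \ref{prop:markov}.

Let $j=\max X$ and $U=(X\setminus\{j\})\cup\{l\}$. If some $u\in X\setminus\{j\}$ lies in $S$, then we can absorb $\phi_j$ into $\phi_u$. So assume $U\cap S=\emptyset$. The predecessor of $i$ in $S\cup\{j\}\cup U\cup\{i\}$ lies in $S\cup\{j\}$. The integrand omits $i$, so its value at every $h\in G^U$ has the same integral. Also, $\theta$ omits $l$, and each $\iota_i\phi_u$ omits $u$. By Lemma \ref{lem:sated}$(c)$, we may therefore replace $\phi_j$ by its conditional expectation onto
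\[
\cE(P,S\cup\{j,i\})\vee\bigvee_{P'\subsetneq P}\cE(P',S\cup\{j\})\vee\bigvee_{u\in U}\cE(P,S\cup\{j,u\}).
\]
By approximation, we may assume that $\phi_j$ is a product of functions from these algebras. Apply $\iota_i$, and absorb the factors of the first two kinds into $\psi$. Absorb the factor for $u\neq l$ into $\iota_i\phi_u$. The factor for $u=l$ lies in $\cB_{P,i}(S\cup\{l\})$, so it can be absorbed into $\theta$. This removes $j$ from $X$.
\end{proof}

\begin{remark}
In Proposition \ref{prop:subst}$(b)$ it matters that the substituted functions omit a place on each side of $i$. For example, in the group of finitary permutations of $\N$, and for fixed $g$, we have $(bg)^{-1}(1)=b^{-1}(1)$ for $m$-almost all $b$. So a substitution at an end of the product can destroy the dependence on a neighboring factor.
\end{remark}

\subsection{A finite system}
We now merge all negative places into the single symbol $0$. An \emph{index} is a pair $\nu=(P,S)$, where $P$ is a shape and $v(P)\seq S\seq\{0,\ldots,k+1\}$. We set $(P',S')\leq(P,S)$ if $P'\seq P$ and $S'\supseteq S$. Define $\cE_\nu=\cE(P,S)$ if $0\notin S$, and otherwise
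\[
\cE_\nu=\bigvee_{j<0}\cE\big(P,(S\setminus\{0\})\cup\{j\}\big).
\]

The family $(\cE_\nu)$ is an independent system. Indeed, for finite $N_0\seq N$, Proposition \ref{prop:markov} shows that the algebras $\cE(P,S)$ with $v(P)\seq S\seq N_0$ form an independent system. (List the pairs with $P=\emptyset$ first, so that the condition at $(\emptyset,\emptyset)$ is trivial.) Now let $N_0$ increase to $N$ and use martingale convergence.

The next proposition is the reason for having infinitely many negative places.

\begin{proposition}\label{prop:layer}$~$
\begin{enumerate}[$(a)$]
\item The function $\bar f=\E(f\mid\cE_{<(\emptyset,\emptyset)})$ belongs to $\cE_{(\emptyset,\{0\})}$.
\item Let $1\leq a<c\leq k$, and let $X$ be the set of indices $(P,S)$ with $a\in v(P)$ and $S\seq[a,c)$. There are subalgebras $\cO_\nu\seq\cE_\nu$, for $\nu\in X$, with the following properties. First, $f^\tau\in\cO_{(\tau,v(\tau))}$ whenever $(\tau,v(\tau))\in X$. Second, if $\phi\in\cO_\nu$, then $\E(\phi\mid\cE_{<\nu})$ belongs to
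\[
\bigvee\{\cO_{\nu'}:\nu'<\nu,\ \nu'\in X\}\vee\bigvee\{\cE_{(P',S')}:(P',S')<\nu,\ S'\not\seq(0,c)\}.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Part $(a)$. Let $\cD_q=\bigvee_{j<q}\cE(\emptyset,\{j\})$, for $q\in\Q$. Translation by $q$ induces an automorphism of $\Gamma$ and a permutation of the samples. Hence it induces an automorphism of $\cE(\emptyset,\emptyset)$, which fixes $f$ and carries $\cD_0$ onto $\cD_q$. So the projections of $f$ onto $\cD_0$ and $\cD_{k+2}$ have the same norm, and therefore coincide. Finally, $\cE_{(\emptyset,\{0\})}=\cD_0\seq\cE_{<(\emptyset,\emptyset)}\seq\cD_{k+2}$.

Part $(b)$. Call a sample $x$ \emph{blind} if, for some $j<0$, every $\gamma\in\Gamma$ supported in $(j,a)$ acts trivially on $V_x$. Define $\cO(P,S)$ in the same way as $\cE(P,S)$, but using only blind samples. For $\nu=(P,S)\in X$, put $\cO_\nu=\cO(P,S)$. The functions $f^\tau$ use no samples, so the first property holds.

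Fix $\nu=(P,S)\in X$. Let $\cD$ be the join of the algebras $\cO(P',S')$ with $P'\seq P$, $S\seq S'\seq N\setminus[1,a)$, and $(P',S')\neq(P,S)$. Then $\cD$ is contained in the displayed algebra. This is clear except for the terms with $a\notin v(P')$. An equivariant function in such a term uses only blind samples and letters greater than $a$. Its value at $\one$ is therefore fixed by $\Gamma^{\{j,a\}}$ for some $j<0$, and so by $\Gamma^{S'\cup\{j\}}$. Thus it omits $j$, as needed.

It remains to show that if $\phi\in\cO_\nu$ and $\phi\not\perp\cE_{<\nu}$, then $\phi\not\perp\cD$. There are $\psi_s\in\cE(P_s,S\cup U_s)$ bounded by $1$, with $P_s\seq P$, $U_s\seq N\setminus S$, and $(P_s,U_s)\neq(P,\emptyset)$, such that
\[
\int\phi(h)\prod_s\psi_s(h)=\epsilon>0\qquad\text{for all }h\in G^U,\text{ where }U=\bigcup_sU_s.
\]
Move the elements of $U\cap[1,a)$ to negative places in an interval $(j,0)$, preserving the order of $U$. Let $U'$ be the new set, and let $h'\in G^{U'}$ correspond to $h$. Then $h'=\gamma h$ for some $\gamma$ supported in $(j,a-1)$. Since $\phi$ is approximated by equivariant functions using finitely many blind samples, we have $\|\phi(h')-\phi(h)\|_1<\epsilon/2$ for all $h$ once $j$ is close enough to $0$.

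Now follow the proof of Lemma \ref{lem:sated}$(a)$, with $U'$ and the maps $h'\mapsto\psi_s(h)$. The set $J$ can be chosen to use only blind samples. Since $S\cup U'$ contains $a$ and misses $[0,a)$, the points defining $\rho$ can be chosen outside $[0,a]$. The new sample is then blind as well, and so $\phi\not\perp\cD$.
\end{proof}

\section{Couplings}\label{sec:couplings}

For a place $j$ and $u\in G$, the \emph{left move at $j$} is the map on $\Omega$ that changes only $h_j$, in such a way that $\pi(h)$ becomes $u\pi(h)$. \emph{Right moves} are defined in the same way, with $\pi(h)u$. Moves commute with $\Gamma$, and they act on $\cE$ by composition, preserving integrals. A move at $j$ fixes the functions that omit $j$. A left move at $j$ reads only the coordinates up to $j$. So it preserves $\cE(P,S)$ if all elements of $S$ exceed $j$, and it commutes with $\iota_i$ for $i>j$. The symmetric statements hold for right moves.

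Take a countable elementary substructure of a sufficiently large $H(\kappa)$ containing all objects defined so far. Replace each of our subalgebras of $\cE$ by the algebra generated by its elements in this substructure. Joins, conditional expectations, the maps $\iota_i$, and the moves are compatible with this replacement. So the independence statements of Section \ref{sec:equiv} persist, and we keep the same notation.

Each $\cE_\nu$ is now generated by a real random variable $z_\nu$. We fix maps $F_\nu$ as in \eqref{eq:noise}. The joint law of any of these variables in $\cE$ will be called \emph{standard}. We call $z_P:=z_{(P,v(P))}$ the \emph{block} of the shape $P$. For $\nu=(P,S)$ and $i\in[k]\setminus v(P)$, put $z^i_\nu=\iota_iz_\nu$. This is a function of $z_{(Pi,S\cup\{i\})}$, and it equals $z_\nu$ if $i\in S$. If $i\notin S$, we call $(\nu,i)$ a \emph{substitution}. It is \emph{enclosed} if $S$ has elements on both sides of $i$.

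\subsection{Generating the blocks}
We generate the blocks by a random process, taking shapes in an order compatible with inclusion. The \emph{inputs} for a shape $P'$ are the variables $z_{(P'',v(P'))}$ with $P''\subsetneq P'$, which are read from earlier blocks. If $P'$ has the form $Pi$, then we generate the further inputs
\[
z^i_\nu=F_\nu(z^i_{<\nu},e^i_\nu)
\]
for the substitutions $(\nu,i)$ with $\nu$ of shape $P$, in increasing order. Then we draw $z_{P'}$ from its standard conditional law given its inputs.

To specify $e^i_\nu$, first draw $\hat e^i_\nu$ from the conditional law of $e_\nu$ given $z_\nu$. Then apply one of the following \emph{rules}, fixed in advance for each substitution.
\begin{enumerate}[$(i)$]
\item \emph{Free}: $e^i_\nu$ is a new independent uniform variable.
\item \emph{Copy}: $e^i_\nu=\hat e^i_\nu$.
\item \emph{$n$-close}: $e^i_\nu$ is uniform in the dyadic interval of length $2^{-n}$ containing $\hat e^i_\nu$.
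\end{enumerate}
The steps may be reordered, as long as each variable is generated after those it uses.

If all rules are free, then the blocks have their standard joint law. This follows from Proposition \ref{prop:subst}$(a)$ and the independence of the system $(\cE_\nu)$.

\begin{remark}\label{rem:density}
Changing a free rule to the $n$-close rule multiplies the law of the process by $2^n$ times the indicator that $e^i_\nu$ and $\hat e^i_\nu$ lie in the same dyadic interval. After these two variables are integrated out, the density is a function of $z_{\leq\nu}$ and $z^i_{\leq\nu}$, bounded by $2^n$. For several changes the densities multiply. For the blocks in a down-set of shapes, only the substitutions used to generate those blocks contribute.
\end{remark}

\begin{proposition}\label{prop:standard}
Suppose that every substitution that is not enclosed is free. Then each block, together with its inputs, has the standard law.
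\end{proposition}
\begin{proof}
We use induction on the number of vertices, the empty shape being trivial. Every shape is contained in a word with the same vertices. So fix a word $\tau i$, put $T=v(\tau)$, and assume the result for shapes with at most $|T|$ vertices.

First generate the blocks of the shapes contained in $\tau$, and the $e^i_\nu$ for the enclosed substitutions of these shapes. Sort the remaining shapes contained in $\tau i$ into groups, according to the shape $P\seq\tau$ left after deleting $i$. Treat the groups in increasing order. In the group of $P$, only the largest shape $Pi$ involves substitutions, and we begin the group by computing its enclosed variables $z^i_\nu$. At this point, the generators of $\cB_{P,i}(v(P))$ are available. The other steps in the group use only these variables and new randomness, and are the same as when all rules are free. So they draw $z_{Pi}$ from its standard conditional law given $\cB_{P,i}(v(P))$.

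Let $y_P=z_{(Pi,T\cup\{i\})}$. We claim that the conditional law of $y_P$, given everything available at that point, depends only on the generators of $\cB_{P,i}(T)$. If $v(P)=T$, this has just been shown. Otherwise $z_{Pi}$ and its inputs are standard by induction, and we apply Proposition \ref{prop:subst}$(b)$ once for each $l\in T\setminus v(P)$.

The generators of $\cB_{P,i}(T)$ are functions of the earlier $y_{P'}$, of $z_{(\tau,T\cup\{i\})}$, and of the enclosed $e^i_\nu$ with $\nu\leq(\tau,T)$. So the $y_P$ are produced from the last two kinds of variables by a procedure that does not depend on the rules. Since $z_\tau$ is standard, the corresponding $\hat e^i_\nu$ are independent, uniform, and independent of $z_{(\tau,T\cup\{i\})}$. Each of the three rules passes this property to the $e^i_\nu$. Hence the $y_P$ have the same joint law as when all rules are free. The same is true of all the inputs and blocks in the groups with $v(P)=T$, which completes the induction.
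\end{proof}

Let $\mu$ be the law obtained by copying at every enclosed substitution and leaving all others free. If $(\nu,i)$ is enclosed, then so is every substitution $(\nu',i)$ with $\nu'\leq\nu$, and therefore $z^i_\nu=z_\nu$ almost surely. In particular,
\begin{equation}\label{eq:inner}
f^{\tau i}=f^\tau\quad\mu\text{-almost surely, whenever }\min v(\tau)<i<\max v(\tau).
\end{equation}
The law $\mu$ may be singular with respect to the standard law. However, it is a limit of absolutely continuous laws.

\begin{lemma}\label{lem:limit}
For each $n$, let $\mu_n$ be a law in which every enclosed substitution is either copied or $n$-close, and all others are free. Then, for bounded Borel functions $\phi_P$,
\[
\int\prod_P\phi_P(z_P)\,d\mu_n\longrightarrow\int\prod_P\phi_P(z_P)\,d\mu.
\]
\end{lemma}
\begin{proof}
Let $(\nu,i)$ be enclosed, with $\nu=(P,S)$, and let $\psi$ be bounded and Borel. Then $\psi(z_\nu)$ is a function of $z_{(P,S\cup\{i\})}$ and the $\hat e^i_{\nu'}$ with $\nu'\leq\nu$. By Proposition \ref{prop:standard} these variables are independent, with a law that does not depend on $n$. Also, $\psi(z^i_\nu)$ is the same function with $e^i_{\nu'}$ in place of $\hat e^i_{\nu'}$. So martingale convergence gives
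\begin{equation}\label{eq:close}
\int|\psi(z^i_\nu)-\psi(z_\nu)|\,d\mu_n\to0.
\end{equation}

We prove the lemma for products over a down-set of shapes, by induction on its size. Let $P'$ be maximal in it. Integrate out $z_{P'}$ and the free substitutions among its inputs. This replaces $\phi_{P'}(z_{P'})$ by a fixed function of the other inputs. Those inputs have the standard law under $\mu$ and under every $\mu_n$. So this function can be approximated in $L^1$, uniformly in $n$, by sums of products of functions of one input each. By \eqref{eq:close}, each enclosed input $z^i_\nu$ may be replaced by $z_\nu$. What remains involves only the other blocks.
\end{proof}

\subsection{Conditioning on outer places}
We will need a conditional form of Proposition \ref{prop:standard}, in which the conditioning involves many blocks at once.

\begin{proposition}\label{prop:window}
Let $0\leq a<c\leq k+2$ be integers. Let $\cC$ be generated by the variables $z_{(P,S)}$ with $v(P)\seq(a,c)$ and $S\not\seq(a,c)$. Let $\tau$ be a nonempty word with $v(\tau)\seq(a,c)$, and let $\cC_\tau$ be generated by those of these variables with $(P,S)\leq(\tau,v(\tau))$. Then, under $\mu$, the conditional law of $z_\tau$ given $\cC$ is its standard conditional law given $\cC_\tau$.
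\end{proposition}
\begin{proof}
We consider only shapes with vertices in $(a,c)$. Let $\phi\in\cE_{(\tau,v(\tau))}$ with $\phi\perp\cC_\tau$. We must show that $\phi\perp\cC$ under $\mu$.

Let $\mu_0$ be the law in which a substitution $((P,S),i)$ is copied if $S\cap(a,c)$ has elements on both sides of $i$, and is free otherwise. Obtain $\mu_n$ from $\mu_0$ by making the remaining enclosed substitutions $n$-close. All of those have $S\not\seq(a,c)$, so $d\mu_n/d\mu_0$ is $\cC$-measurable by Remark \ref{rem:density}. If $\phi\perp\cC$ under $\mu_0$, then the same holds under every $\mu_n$, and hence under $\mu$ by Lemma \ref{lem:limit}. So we may work with $\mu_0$.

Under $\mu_0$, the algebra $\cA$ generated by the blocks is built by successive independent amalgamations. The algebra of $z_{P'}$ is attached along the algebras $\cE_{(P'',v(P'))}$ with $P''\subsetneq P'$. If $P'=Pi$, it is also attached along the algebras $\iota_i\cE_{(P,S)}$, identified with $\cE_{(P,S)}$, where $S\seq(a,c)$ has elements on both sides of $i$. Left moves at places $j\leq a$ and right moves at places $j\geq c$ preserve all these algebras and identifications. So the group that they generate acts on $\cA$, and we still write this action as composition. The algebra $\cC$ is generated by functions that are fixed by the moves at a single place of $N\setminus(a,c)$.

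Suppose, for a contradiction, that $\int\phi\prod_{j\in U}\psi_j=\epsilon>0$, where $U\seq N\setminus(a,c)$ is finite, $|\psi_j|\leq1$, and $\psi_j$ is fixed by the moves at $j$. Let $\Xi$ be the group generated by the moves at the places in $U$. An element of $\Xi$ multiplies the partial products $\prod_{l\leq j}h_l$ (for $j\in U$, $j\leq a$) by constants on the left, and the partial products $\prod_{l\geq j}h_l$ (for $j\in U$, $j\geq c$) by constants on the right. It is determined by these constants, which are arbitrary. Hence $\xi\mapsto\xi\one$ is a bijection from $\Xi$ to $G^U$. If $\xi\one$ and $\xi'\one$ differ only at $j$, then $\xi'\xi^{-1}$ is a move at $j$. So the map $\xi\one\mapsto\psi_j\circ\xi$ on $G^U$ omits $j$.

Evaluation at $\one$ identifies the family $(\phi\circ\xi)_{\xi\in\Xi}$ with $(\phi(h))_{h\in G^U}$. Moreover, $\int(\phi\circ\xi)\prod_j(\psi_j\circ\xi)=\epsilon$ for every $\xi$. By Lemma \ref{lem:sated}$(b)$, we have $\phi\not\perp\bigvee_{j\in U}\cE(\tau,v(\tau)\cup\{j\})$. This contradicts $\phi\perp\cC_\tau$.
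\end{proof}

\section{The productset property in amenable groups}\label{sec:proof}

We use the hypergraph removal lemma of Gowers and of Nagle, R\"odl, Schacht, and Skokan, in the following form.

\begin{fact}\textnormal{\cite[Theorem 1.13]{Tao}}\label{fact:removal}
For every finite set $X$, $r\in\N$, and $\delta>0$, there is $\eta>0$ with the following property. Let $Y$ be finite and nonempty, and let $W_1,\ldots,W_r\seq Y^X$, where $W_s$ depends only on the coordinates in $X_s\seq X$. If $\bigcap_sW_s$ has density at most $\eta$, then it can be made empty by deleting from each $W_s$ a set of density at most $\delta$ that depends only on $X_s$.
\end{fact}

In \cite{Tao} the sets $X_s$ are distinct and have the same size. This can be arranged by giving each $X_s$ extra coordinates of its own, which are afterwards fixed at their best values.

\begin{corollary}\label{cor:removal}
For every finite set $X$, $r\in\N$, and $\delta>0$, there is $\eta>0$ with the following property. Let $W_1,\ldots,W_r\seq[0,1]^X$ be Borel, where $W_s$ depends only on $X_s\seq X$. Let $\lambda$ be a probability measure on $[0,1]^X$ whose marginal on each $X_s$ is Lebesgue measure. If $\Leb(\bigcap_sW_s)<\eta$, then $\lambda(\bigcap_sW_s)\leq\delta$.
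\end{corollary}
\begin{proof}
Approximate each $W_s$ by a union of dyadic boxes depending only on $X_s$, and apply Fact \ref{fact:removal} with $\delta/2r$. The approximation error and the deleted set for $W_s$ depend only on $X_s$, so their $\lambda$-measure equals their Lebesgue measure.
\end{proof}

Let $\eta(\delta)\in(0,1]$ be a value that works in Corollary \ref{cor:removal} whenever $|X|$ and $r$ are at most the number of indices.

\subsection{The two ends of the product}
Given integers $n_1,\ldots,n_k$, we modify the rules for $\mu$ as follows: a substitution $((P,S),i)$ that is not enclosed, but has $0\in S$, is made $n_i$-close. Let $\mu^*$ be the resulting law. Remark \ref{rem:density} has the following consequences.
\begin{enumerate}[$(i)$]
\item We have $\mu^*\ll\mu$. So \eqref{eq:inner} holds under $\mu^*$, and the law of each block with its inputs is absolutely continuous with respect to the standard law.
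\item If $v(\tau)\seq[1,c)$, then the law of $z_\tau$ has density bounded in terms of $k$ and $n_1,\ldots,n_{c-1}$.
\item Proposition \ref{prop:window} holds for $\mu^*$, because on the shapes with vertices in $(a,c)$ the density $d\mu^*/d\mu$ is $\cC$-measurable.
\end{enumerate}

We consider two kinds of \emph{steps}. Each has a set $\cT$ of words, an interval called its \emph{window}, and a letter to be appended. In both cases, let $K$ be the down-set generated by the indices $(\tau,v(\tau))$ for $\tau\in\cT$. Let $w$ be the tuple of variables $z_{(P,S)}$, for $(P,S)\in K$ with $S$ not contained in the window.

\emph{The left step $L_a$, for $1\leq a\leq k$.} The set $\cT$ consists of the nonempty words in $(a,k]$, the window is $(a,k+2)$, and the letter is $a$. Let $X$ be the set of $(P,S)\in K$ with $S$ contained in the window, and put $o_\nu=z_\nu$ for $\nu\in X$.

\emph{The right step $R_{a,c}$, for $1\leq a<c\leq k$.} The set $\cT$ consists of the words in $[a,c)$ that contain $a$, the window is $(0,c)$, and the letter is $c$. Let $X$ be as in Proposition \ref{prop:layer}$(b)$, and let $o_\nu$ generate $\cO_\nu$ for $\nu\in X$.

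In either case, $X$ is upward closed in $K$. The standard conditional law of $o_\nu$ given $z_{<\nu}$ depends only on those $o_{\nu'}$ and those entries of $w$ whose indices are below $\nu$. So, as in \eqref{eq:noise}, we can generate the $o_\nu$ recursively from $w$ and a uniform point $u\in[0,1]^X$. For $\tau\in\cT$, the condition $f^\tau=1$ becomes a Borel condition $u\in W_\tau(w)$, which involves only the entries of $u$ and $w$ with index at most $(\tau,v(\tau))$. For every value of $w$, define
\[
p(w)=\Leb\Big(\bigcap_{\tau\in\cT}W_\tau(w)\Big).
\]
The point of the next lemma is that its bound does not depend on $n_1,\ldots,n_k$.

\begin{lemma}\label{lem:step}
Fix a step. Let $Z$ be an event with $\mu^*(Z)\geq\delta$, on which $f^\tau=1$ for all $\tau\in\cT$. Then $\int_Zp(w)\,d\mu^*\geq\frac12\delta\,\eta(\delta/2)$.
\end{lemma}
\begin{proof}
For $\nu\in X$, draw $u_\nu$ independently from its conditional law given $o_\nu$ and the variables from which $o_\nu$ is generated. Then $u\in\bigcap_\tau W_\tau(w)$ almost surely on $Z$. Let $\lambda_w$ be the conditional law of $u$ given $w$, under $\mu^*$. Apply Proposition \ref{prop:window} for $\mu^*$ to the window of the step. It shows that, for each $\tau\in\cT$, the marginal of $\lambda_w$ on $\{\nu\in X:\nu\leq(\tau,v(\tau))\}$ is almost surely Lebesgue measure. By Corollary \ref{cor:removal}, the event $Z\cap\{p(w)<\eta(\delta/2)\}$ has measure at most $\delta/2$. The lemma follows.
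\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We perform the steps in the following order: for $a=k,k-1,\ldots,1$, first $L_a$ and then $R_{a,a+1},\ldots,R_{a,k}$. Let $M$ be the total number of steps, and define
\[
\delta_0=\tfrac12m(A),\qquad\delta_{t+1}=\tfrac14\,\delta_0\,\delta_t\,\eta(\delta_t/2),\qquad\epsilon=\delta_M.
\]

\emph{Choice of the $n_i$.} By Proposition \ref{prop:layer}$(a)$, $\bar f$ is a function of $z_{(\emptyset,\{0\})}$. Let $\bar f^i$ be the same function of $z^i_{(\emptyset,\{0\})}$. For a right step $R_{a,c}$, let $w^c$ be obtained from $w$ by replacing each $z_\nu$ with $z^c_\nu$. We choose $n_1,\ldots,n_k$ successively so that
\begin{equation}\label{eq:errors}
\int|\bar f^c-\bar f|\,d\mu^*\leq\epsilon\quad\text{and}\quad\int|p(w^c)-p(w)|\,d\mu^*\leq\epsilon
\end{equation}
for all $c\in[k]$ and all right steps $R_{a,c}$.

To see that this is possible, note that every substitution used in $\bar f^c$ or $w^c$ is either copied or $n_c$-close. Indeed, an index $(P,S)$ of an entry of $w$ has $a\in S$, and has either $0\in S$ or $\max S\geq c$. The first integral in \eqref{eq:errors} thus tends to $0$ as $n_c\to\infty$, just as in \eqref{eq:close}. For the second, we have
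\[
|p(w^c)-p(w)|\leq\sum_{\tau\in\cT}\Leb\big(W_\tau(w^c)\,\triangle\,W_\tau(w)\big).
\]
The term for $\tau$ involves only $z_\tau$ and the randomness in the rules for the letter $c$. If $z_\tau$ is standard, then its expectation tends to $0$ by the argument for \eqref{eq:close}. By $(ii)$, the same is true under $\mu^*$, once $n_1,\ldots,n_{c-1}$ are fixed.

\emph{The induction.} Let $Z_0=\{\bar f\geq\delta_0\}$. Since $z_\emptyset$ is standard and $\int\bar f=m(A)$, we have $\mu^*(Z_0)\geq\delta_0$. A step with letter $i$ passes from $Z_t$ to $Z_{t+1}$ by imposing $f^{\tau i}=1$ for all $\tau\in\cT$. The left step $L_a$ also imposes $f^a=1$.

Consider any word $\tau i$. If $\tau$ is empty or $i<\min v(\tau)$, then $f^{\tau i}=1$ is imposed by $L_i$. If $i>\max v(\tau)$, it is imposed by $R_{\min v(\tau),i}$. Otherwise $f^{\tau i}=f^\tau$ by \eqref{eq:inner}. By induction on the length of words, it follows that at the start of each step we have $f^\tau=1$ on $Z_t$ for all $\tau\in\cT$. In the same way, $f^\sigma=1$ on $Z_M$ for every nonempty word $\sigma$. We now show that $\mu^*(Z_t)\geq\delta_t$ for all $t$.

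Suppose that the next step is $L_a$. The event $Z_t$ is determined by the blocks with vertices in $(a,k]$. Given these blocks, generate the $z^a_\nu$ for $\nu\in K$. If $\nu\notin X$, then $z^a_\nu=z_\nu$, since either $a\in S$ or the substitution is enclosed. If $\nu\in X$, the substitution is free. So the conditional probability that $f^{\tau a}=1$ for all $\tau\in\cT$ is $p(w)$. Next generate the remaining $z^a_\nu$ of empty shape. The last of these, with $\nu=(\emptyset,\emptyset)$, is free, and gives $f^a=1$ with conditional probability $\bar f^a$. Since $\bar f\geq\delta_0$ on $Z_t$, \eqref{eq:errors} and Lemma \ref{lem:step} give
\[
\mu^*(Z_{t+1})\geq\delta_0\int_{Z_t}p(w)\,d\mu^*-\epsilon\geq2\delta_{t+1}-\epsilon\geq\delta_{t+1}.
\]

Suppose that the next step is $R_{a,c}$. The event $Z_t$ is determined by the blocks with vertices in $(a,k]$, the variables $z^a_\nu$ for indices of those shapes, and the blocks with vertices in $[a,c)$. All of these can be generated before the $z^c_\nu$ with $\nu\in X$, and so can the $z^c_\nu$ with $\nu\in K\setminus X$. The substitutions $(\nu,c)$ with $\nu\in X$ are free. So each such $z^c_\nu$ is drawn from its standard conditional law given $z^c_{<\nu}$. By $(i)$, the law of $z^c_{<\nu}$ is absolutely continuous with respect to the standard law. Hence Proposition \ref{prop:layer}$(b)$ applies at each $\nu\in X$, and the variables $\iota_co_\nu$ are generated from $w^c$ by the recursion used to define $p$. The conditional probability that $f^{\tau c}=1$ for all $\tau\in\cT$ is therefore $p(w^c)$. By \eqref{eq:errors} and Lemma \ref{lem:step},
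\[
\mu^*(Z_{t+1})=\int_{Z_t}p(w^c)\,d\mu^*\geq\int_{Z_t}p(w)\,d\mu^*-\epsilon\geq\delta_{t+1}.
\]

\emph{Conclusion.} Let $\sigma$ range over the words of length $k$. We have shown that $\int\prod_\sigma f^\sigma\,d\mu^*>0$, and so $\int\prod_\sigma f^\sigma\,d\mu>0$. Let $\mu_n$ be the law in which all enclosed substitutions are $n$-close and all others are free. By Lemma \ref{lem:limit}, $\int\prod_\sigma f^\sigma\,d\mu_n>0$ for some $n$. By Remark \ref{rem:density}, $\mu_n$ is absolutely continuous with respect to the standard law. This proves \eqref{eq:goal}, and with it Theorem \ref{thm:main}.\qed

\subsection{One-sided density}
The Banach density of a subset $A$ of an amenable group, as used in \cite{ACG}, is the supremum of $m(A)$ over the left-invariant means $m$.

\begin{corollary}\label{cor:stable}
Let $G$ be an infinite amenable group, and let $A\seq G$ be a stable set of positive Banach density. Then $A$ has the $k$-fold productset property for every $k$.
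\end{corollary}
\begin{proof}
All left-invariant means take the same value on a stable set \cite[Theorem 1.1 and Lemma 6.1]{Conant}. In particular, $m(A)>0$ for any bi-invariant mean $m$, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{remark}\label{rem:left}
Without stability, left and right densities can differ drastically (see \cite{BCRZ}), and Theorem \ref{thm:main} fails for left-invariant means. Let $G$ be the group of finitary permutations of the positive integers, and let $g_n$ exchange $t$ and $n+t$ for all $t\leq n$. The sets $A_n=\operatorname{Sym}(n)g_n$ form a left F{\o}lner sequence. So the union $A$ of the $A_n$, over the powers $n$ of $4$, has Banach density $1$. Every $x\in A_n$ satisfies $x(t)=n+t$ for $t\leq n$. It follows that $xg\notin A$ whenever $n$ is a power of $4$, $x\in A_n$, and $1\neq g\in\operatorname{Sym}(n)$. Thus $A\cap Ag^{-1}$ is finite for all $g\neq1$, and $A$ contains no product of two infinite sets.
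\end{remark}

\begin{thebibliography}{99}

\bibitem{AJS} E. Ackelsberg, A. Jamneshan, and O. Shalom, \emph{Unique ergodicity of systems of finite order and the density finite sums theorem in arbitrary abelian groups}, arXiv:2611.09333.

\bibitem{ACG} U. Andrews, G. Conant, and I. Goldbring, \emph{Definable sets containing productsets in expansions of groups}, arXiv:1701.07791.

\bibitem{Austin} T. Austin, \emph{Non-conventional ergodic averages for several commuting actions of amenable groups}, J. Anal. Math. \textbf{130} (2016), 243--274.

\bibitem{BCRZ} V. Bergelson, C. Christopherson, D. Robertson, and P. Zorin-Kranich, \emph{Finite products sets and minimally almost periodic groups}, arXiv:1402.4736.

\bibitem{Conant} G. Conant, \emph{Stability in a group}, arXiv:1902.07194.

\bibitem{DGJLLM} M. Di Nasso, I. Goldbring, R. Jin, S. Leth, M. Lupini, and K. Mahlburg, \emph{On a sumset conjecture of Erd\H{o}s}, arXiv:1307.0767.

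\bibitem{ES} G. Elek and B. Szegedy, \emph{A measure-theoretic approach to the theory of dense hypergraphs}, arXiv:0810.4062.

\bibitem{KMRR} B. Kra, J. Moreira, F. K. Richter, and D. Robertson, \emph{Infinite sumsets in sets with positive density}, arXiv:2206.01786.

\bibitem{survey} B. Kra, J. Moreira, F. K. Richter, and D. Robertson, \emph{Problems on infinite sumset configurations in the integers and beyond}, arXiv:2311.06197.

\bibitem{LS} S. Li and Y. Su, \emph{Solutions to several problems on infinite sumset configurations}, arXiv:2610.39637.

\bibitem{MPP1} A. Martin-Pizarro and D. Palac\'in, \emph{Stabilizers, measures and IP-sets}, arXiv:1912.07252.

\bibitem{MPP2} A. Martin-Pizarro and D. Palac\'in, \emph{Infinite sumsets via model theory}, arXiv:2611.11543.

\bibitem{MRR} J. Moreira, F. K. Richter, and D. Robertson, \emph{A proof of a sumset conjecture of Erd\H{o}s}, Ann. of Math. (2) \textbf{189} (2019), 605--652.

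\bibitem{Shelah} S. Shelah, \emph{Classification theory and the number of non-isomorphic models}, second ed., North-Holland, Amsterdam, 1990.

\bibitem{Tao} T. Tao, \emph{A variant of the hypergraph removal lemma}, J. Combin. Theory Ser. A \textbf{113} (2006), 1257--1280.

\end{thebibliography}

\end{document}
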